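\documentclass[12pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\vm}{\mathbf{m}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\size}{size}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[lemma]{Remark}

\title{Finding integer points on curves of positive genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
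We prove that the integer points of absolute value at most $N$ on a plane curve of positive genus can be found in time polylogarithmic in $N$ and singly exponential in the size of the equation, and that their number obeys the same bound. For such curves, this solves the search part of Smale's fifth problem and reduces the problem to a height bound of Baker type, which we do not prove. We also improve Heath-Brown's exponent $2/d$ for rational points on curves of positive genus by an amount polynomial in $1/d$. The proofs use neither descent nor the Mordell--Weil group.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the cost of solving an equation $f(X,Y)=0$ in integers, when the curve it defines has positive genus and the degree of $f$ is allowed to grow. By Siegel's theorem, there are finitely many solutions. The general methods for counting or finding them pass through the Jacobian or through unramified covers, and lead to estimates which are doubly exponential in the degree.

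We show that the solutions with $|X|,|Y|\leq N$ can be counted and found at a cost which is polylogarithmic in $N$ and singly exponential in the size of $f$ (Theorem~\ref{thm:int}). There is no condition on the points at infinity. The same argument gives a subexponential estimate for rational points (Theorem~\ref{thm:rat}).

\medskip

Let $f=\sum f_{ij}X^iY^j\in\bZ[X,Y]$ have total degree $d$. We write
\[
H=\max|f_{ij}|,\qquad \size(f)=\sum_{i+j\leq d}\max\{1,\log|f_{ij}|\}.
\]
A quantity is {\it exponentially bounded} if it is at most $2^{\size(f)^k}$, with $k$ independent of~$f$. The fifth problem on Smale's list \cite{Sma98} is the following.

\begin{problem}[Smale]\label{prob:smale}
Can one decide, in exponentially bounded time, whether $f(X,Y)=0$ has a solution in integers?
\end{problem}

For curves of positive genus, there are two difficulties: to bound the solutions, and to search up to the bound.

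Where Baker's method applies, it typically gives $|X|,|Y|\leq N$ with $\log N$ exponentially bounded. We call this a bound {\it of Baker type}. Such bounds are known, for example, for hyperelliptic equations \cite{Bak69} and in genus one \cite{Sch92}. For recent effective bounds which depend on a Mordell--Weil basis, see Harrison \cite{Hrs26} and Mello \cite{Mel26}.

A bound of Baker type leaves doubly exponentially many candidates. The determinant method of Bombieri and Pila \cite{BP89}, and the lattice methods of Coppersmith \cite{Cop97} and Elkies \cite{Elk00}, still require a power of $N$ steps. For special equations one can search through exponents of units instead. In general, Smale formulates a much stronger height hypothesis, namely that the least solution has polynomially many digits.

Even the number of solutions in this range presents a difficulty. The bounds of Silverman \cite{Sil87}, Helfgott--Venkatesh \cite{HV06} and Dimitrov--Gao--Habegger \cite{DGH21} are exponential in the Mordell--Weil rank, and the bound for the rank given by descent is exponential in the genus. Thus R\'emond \cite{Rem10} bounds the number of rational solutions, when it is finite and $H\geq3$, by $\exp(5^{d^4}\log H\log\log H)$. Corvaja and Zannier \cite{CZ03} count integer points without the Jacobian, but they require at least three points at infinity.

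Our main theorem removes the second difficulty for all curves of positive genus. From now on, $f$ is absolutely irreducible and the curve $f=0$ has geometric genus at least one. In particular, $d\geq3$. For an integer $N\geq 3$, we put
\[
\Delta=(d^dH)^d\log N.
\]

\begin{theorem}\label{thm:int}
There is an absolute constant $c_1$ such that the equation $f(X,Y)=0$ has at most $\Delta^{c_1d^2}$ integer solutions with $|X|,|Y|\leq N$. A deterministic algorithm, given $f$ and $N$, lists them in at most $\Delta^{c_1d^2}$ bit operations.
\end{theorem}

It follows that the length of the answer is the only obstruction to solving these equations in exponential time.

\begin{corollary}\label{cor:smale}
Let $\cF$ be any set of polynomials $f$ as above.
\begin{enumerate}
\item The integer solutions of the equations $f=0$, for $f\in\cF$, can be listed in exponentially bounded time if and only if they satisfy a bound of Baker type.
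\item Problem~\ref{prob:smale} has a positive answer for $\cF$ if the least solutions of the soluble equations in $\cF$ satisfy a bound of Baker type.
\end{enumerate}
\end{corollary}

\begin{remark}
We prove no height bound, and so we do not solve Problem~\ref{prob:smale} in full. Mello \cite[\S1]{Mel26} reports a preprint of OpenAI claiming an effective form of Vojta's conjecture, and a related announcement of Alp\"oge. We have not examined these and make no use of them. A proof of Smale's polynomial hypothesis would give Corollary~\ref{cor:smale}(2) by exhaustive search. We also point out that the interest of the counting statement in Theorem~\ref{thm:int} lies in its dependence on $d$, since for fixed $d$ descent already gives good bounds.
\end{remark}

We turn to rational points. The {\it height} of a point of $\bP^2(\bQ)$ is the largest absolute value of its coordinates, taken to be coprime integers. Let $n(f,N)$ denote the number of rational points of height at most $N$ on the projective closure of $f=0$.

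\begin{theorem}\label{thm:rat}
There is an absolute constant $c_2\geq1$ such that
\[
n(f,N)\leq\exp\bigl(c_2\,d\sqrt{\log N\log\Delta}\bigr).
\]
These points can be listed deterministically in a number of bit operations satisfying the same bound.
\end{theorem}

Heath-Brown \cite{HB02} proved that $n(f,N)\ll_{d,\epsilon}N^{2/d+\epsilon}$ in any genus, and Walsh \cite{Wal15} removed the $\epsilon$. In positive genus, Ellenberg and Venkatesh \cite{EV05} used descent to lower the exponent to $2/d-\delta$, for some $\delta>0$ depending on $d$, with $\delta=1/450$ for cubics. Theorem~\ref{thm:rat} gives a saving which is polynomial in $1/d$.

\begin{corollary}\label{cor:uniform}
There is an absolute constant $c_3>0$ such that
\[
n(f,N)\ll_d N^{2/d-c_3/d^7}.
\]
The implied constant does not depend on the coefficients of $f$.
\end{corollary}

\subsection*{Ideas of the proof}

As in \cite{BP89,Cop97}, we construct polynomials whose values at our points are integers of absolute value less than one. To make use of the genus, we first add a coordinate. Positive genus provides a rational function $\zeta$ whose polar parts at infinity are not those of any function regular on the affine curve. To an integer point $p$ we attach the integer $z=\lceil\zeta(p)\rceil$, and we put $t=z-\zeta(p)\in[0,1)$.

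There are polynomials in $x,y,z$, of any degree $K$ in $z$, which have a pole of order at most $d$ in $x$ when they are rewritten in terms of $t$. We take $K$ of the order of $\log N$, up to logarithmic factors. We can then make such a polynomial smaller than a power of $1/N$ while confining $t$ only to an interval whose length is a power of $1/\Delta$. So few intervals are needed.

For each interval we construct two polynomials, one monic on the affine curve and one monic at infinity. If they had a common factor, the average of its roots would be regular on the affine curve and would have the polar parts of $\zeta$. Hence their resultant in $z$ is non-zero, and it cuts out the points that we seek.

Geometrically, we are working on a non-trivial $\mathbb{G}_a$-torsor over the projective curve. The fact that such a torsor contains no complete curve is classical; compare Serre's example in \cite[Ch.~VI, \S3]{Har70}. On elliptic curves, polynomials with the same behaviour at infinity occur as equations of spectral curves in work of Krichever \cite{Kri80}. The use of a very large degree in one variable to exploit a weak approximation is familiar from the Thue--Siegel method, as in Bombieri's paper \cite{Bom93}.

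\subsection*{Structure of the paper}

Section~\ref{sec:prelim} normalises the equation and introduces the extra coordinate. Section~\ref{sec:aux} constructs the auxiliary curves. Theorems~\ref{thm:int} and~\ref{thm:rat} are proved in Section~\ref{sec:thms}, and the two corollaries in Section~\ref{sec:cors}.

\section{Preliminaries}\label{sec:prelim}

Here we fix notation and prove three lemmas. Constants implied by $O(\cdot)$ are absolute. We use freely the fact that resultants of integer polynomials in at most three variables, written densely, can be computed in polynomial time, as can the rational roots of an integer polynomial in one variable \cite{LLL82}.

\subsection{Normalised equations}\label{sec:normal}

\begin{definition}
Let $\Lambda\geq4^{d+2}$ be an integer. An absolutely irreducible polynomial $g\in\bZ[x,y]$ defining a curve of positive genus is {\bf $\Lambda$-normalised} if
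\begin{equation}\label{eq:normal}
g=y^d+\sum_{j<d,\ i+j\leq d}g_{ij}x^iy^j
\quad\text{and}\quad
\sum_{j<d,\ i+j\leq d}|g_{ij}|\Lambda^j\leq\Lambda^d.
\end{equation}
\end{definition}

We may put $f$ in this form with
\begin{equation}\label{eq:Lambda}
\Lambda=(d+1)^{d+2}H.
\end{equation}
Indeed, let $f_d$ be the homogeneous part of $f$ of degree $d$, and choose $a\in\{0,\dots,d\}$ with $\gamma:=f_d(a,1)\neq0$. Write $f(x+aY,Y)=\sum f'_{ij}x^iY^j$. Then $f'_{0d}=\gamma$ and $\sum|f'_{ij}|\leq\Lambda$. The polynomial
\[
g(x,y)=\gamma^{d-1}f(x+ay/\gamma,\,y/\gamma)
\]
has $g_{ij}=\gamma^{d-1-j}f'_{ij}$ for $j<d$, and \eqref{eq:normal} follows from $|\gamma|\leq\Lambda$. The change of coordinates is
\begin{equation}\label{eq:change}
(x,y)=(X-aY,\ \gamma Y),
\end{equation}
which takes integer points to integer points.

Until the end of Section~\ref{sec:aux}, we fix a $\Lambda$-normalised polynomial $g$. Put $\xi=1/x$ and $\eta=y/x$. On the curve $g=0$, we have
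\begin{equation}\label{eq:infinity}
\eta^d+\sum g_{ij}\xi^{d-i-j}\eta^j=0.
\end{equation}
The left-hand side is again a $\Lambda$-normalised polynomial. At a real point with $|\xi|\leq1$, we have
\begin{equation}\label{eq:eta}
|\eta|\leq\Lambda,
\end{equation}
for otherwise \eqref{eq:normal} would give $\sum|g_{ij}||\eta|^{j}<|\eta|^d$, contradicting \eqref{eq:infinity}.

\subsection{The coordinate ring}\label{sec:ring}

Let $\cR=\bZ[x,x^{-1},y]/(g)$. It is a domain, with $\bZ$-basis $x^iy^j$ for $i\in\bZ$ and $0\leq j<d$. We use the following submodules:
\begin{itemize}
\item[] $\cR^+:=$ the span of the basis elements with $i\geq0$;
\item[] $\cR^-:=$ the span of the basis elements with $i<0$;
\item[] $\cR_m:=$ the span of the basis elements with $i+j\leq m$.
\end{itemize}
Thus $\cR^+$ is the image of $\bZ[x,y]$ and $\cR=\cR^+\oplus\cR^-$. We write $u=u^++u^-$ for the corresponding decomposition of an element. Reduction modulo $g$ does not raise the total degree, so $\cR_m\cR_{m'}\subset\cR_{m+m'}$. Moreover,
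\[
\cR^-\subset\cR_d=x^d\cR_0,
\]
and $\cR_0$ has basis $\xi^i\eta^j$ for $i\geq0$ and $0\leq j<d$.

We define a norm on $\cR$ by
\[
\Bigl\|\sum u_{ij}x^iy^j\Bigr\|=\sum|u_{ij}|\Lambda^j.
\]
Then $\|u^{\pm}\|\leq\|u\|$ and $\|x^{\pm1}u\|=\|u\|$. By \eqref{eq:normal}, we also have $\|yu\|\leq\Lambda\|u\|$.

\subsection{Split functions}

Let $L$ be the fraction field of $\cR$, that is, the function field of the curve over $\bQ$. We call a place of $L/\bQ$ {\it infinite} if it is a pole of $x$, and {\it finite} otherwise. By \eqref{eq:normal} and \eqref{eq:infinity}, the elements of $\cR^+$ are regular at the finite places and the elements of $\cR_0$ are regular at the infinite places.

\begin{definition}
An element of $L$ is {\bf split} if it is the sum of an element regular at all finite places and an element regular at all infinite places. A {\bf test monomial} is a function $x^iy^j$ with $0\leq j<d$ and $-j<i<0$.
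\end{definition}

There are fewer than $d^2$ test monomials. The next lemma is the only point at which the genus is used.

\begin{lemma}\label{lem:nonsplit}
Some test monomial is not split.
\end{lemma}

\begin{proof}
The split elements form a $\bQ$-vector space. It contains the basis elements $x^iy^j$ with $i\geq0$ and those with $i+j\leq0$. Suppose that it contains the test monomials. Then it contains $\cR$. Any element of $L$ has the form $\sum_{j<d}\phi_j\eta^j$ with $\phi_j\in\bQ(x)$, and each $\phi_j$ is the sum of a polynomial and a rational function regular at $x=\infty$. Therefore every element of $L$ is split.

Let $\omega\neq0$ be a regular differential on the smooth projective model of the curve. For $\phi\in L\otimes_\bQ\Qbar$, put
\[
\ell(\phi)=\sum_{x(P)=\infty}\res_P(\phi\,\omega),
\]
where $P$ runs over geometric points of the model. Clearly $\ell(\phi)=0$ if $\phi$ is regular at the infinite places. By the residue theorem, the same holds if $\phi$ is regular at the finite places. So $\ell$ vanishes on $L$, and hence identically. However, by weak approximation, we can choose $\phi$ so that $\phi\,\omega$ has a simple pole at one pole of $x$ and is regular at the others. Then $\ell(\phi)\neq0$, a contradiction.
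\end{proof}

\subsection{The extra coordinate}\label{sec:lift}

Fix a test monomial $\zeta$. Let $z$ and $t$ be indeterminates related by $z=\zeta+t$.

\begin{definition}
A polynomial $F\in\cR^+[z]$ is {\bf admissible} if $F(\zeta+t)\in\cR_d[t]$. In this case, we put
\[
F^*(t)=x^{-d}F(\zeta+t)\in\cR_0[t].
\]
\end{definition}

Let $p$ be a rational point of $g=0$ with $x(p)=r/s$, where $r$ and $s$ are coprime non-zero integers. Then
\[
\zeta(p)\in\bZ[1/rs]=\bZ[1/r]+\bZ[1/s]
\]
because $y(p)$ is integral over $\bZ[1/s]$. Since $\bZ[1/r]\cap\bZ[1/s]=\bZ$, there is a unique number $t(p)\in\bZ[1/r]\cap[0,1)$ such that
\[
z(p):=\zeta(p)+t(p)\in\bZ[1/s].
\]
If $p$ is an integer point, then $z(p)=\lceil\zeta(p)\rceil$.

\begin{lemma}\label{lem:integral}
If $F$ is admissible and $|F^*(p,t(p))|<|r|^{-d}$, then $F(p,z(p))=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:normal} and \eqref{eq:infinity}, we have $y(p)\in\bZ[1/s]$ and $\eta(p)\in\bZ[1/r]$. Hence the number
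\[
s^dF(p,z(p))=r^dF^*(p,t(p))
\]
lies in $\bZ[1/s]\cap\bZ[1/r]=\bZ$. By hypothesis, its absolute value is less than one.
\end{proof}

\subsection{Lattices}

We need a constructive form of the box principle. We write $|\cdot|_2$ for the Euclidean norm.

\begin{lemma}\label{lem:LLL}
Let $n$ and $A$ be positive integers and let $K=2n$. Let $\Phi$ be a rational $n\times(K+1)$ matrix of Euclidean operator norm at most one. Then one can find, in polynomial time, a non-zero $\vm\in\bZ^{K+1}$ such that
\[
|\vm|_2\leq2^KA\quad\text{and}\quad|\Phi\vm|_2\leq2^KA^{-1}.
\]
\end{lemma}

\begin{proof}
The vectors $(\vm,A^2\Phi\vm)$ form a lattice of rank $K+1$. As $\Phi$ has rank at most $n$, the covolume of this lattice is
\[
D=\det(I+A^4\Phi^T\Phi)^{1/2}\leq(2A^4)^{n/2}.
\]
The algorithm of Lenstra, Lenstra and Lov\'asz \cite[\S1]{LLL82} finds, in polynomial time, a non-zero lattice vector of length at most $2^{K/4}D^{1/(K+1)}\leq 2^{K/4}(2A^4)^{1/4}\leq2^KA$.
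\end{proof}

\section{Auxiliary curves}\label{sec:aux}

In this section, we show that the rational points of bounded height for which $(\xi(p),t(p))$ lies in a small box are cut out by a curve of small degree.

\subsection{Boxes}\label{sec:boxes}

Let $B\geq3$, $\rho$, $U$ and $V$ be positive integers satisfying
\begin{equation}\label{eq:params}
\rho\geq\Lambda^{d+2}\log B,\qquad
\rho^{10d}\leq U\leq B,\qquad
\log U\log V\geq80d^2\log B\log\rho.
\end{equation}
Let $\xi_0,t_0\in\bQ\cap[-1,1]$, and let $\zeta$ be a test monomial. We denote by $\Sigma$ the set of rational points $p$ of $g=0$ such that $x(p)=r/s$ in lowest terms, with $0<s\leq|r|\leq B$, and
\[
|\xi(p)-\xi_0|\leq U^{-1},\qquad|t(p)-t_0|\leq V^{-1}.
\]

\begin{proposition}\label{prop:box}
If $\zeta$ is not split, then $\Sigma$ has at most $2d^3\log B$ elements.

Moreover, there is an algorithm which takes $g$, $\Lambda$ and the above data, runs in time polynomial in $d$ and their bit length, and returns a list of rational points of $g=0$. If $\zeta$ is not split, the list contains $\Sigma$.
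\end{proposition}

\subsection{Two families of admissible polynomials}\label{sec:families}

Let $\mu\in\{1,x^d\}$. Put $a_0=b_0=\mu$ and, for $l\geq1$, define recursively
\[
e_l=\sum_{i=1}^l\binom li a_{l-i}\zeta^i,\qquad a_l=-e_l^+,\qquad b_l=e_l^-.
\]
For all $l\geq0$, we then have
\[
a_l\in\cR^+,\qquad b_l\in\cR_d,\qquad b_l=\sum_{i=0}^l\binom li a_{l-i}\zeta^i.
\]
For $k\geq0$, put
\[
F_{\mu,k}(z)=\sum_{l=0}^k\binom kl a_lz^{k-l}.
\]
This polynomial has degree $k$ and leading coefficient $\mu$. By the binomial theorem,
\begin{equation}\label{eq:shift}
F_{\mu,k}(\zeta+t)=\sum_{l=0}^k\binom kl b_lt^{k-l},
\end{equation}
so it is admissible.

For any admissible $F$, there is a unique finite expansion
\begin{equation}\label{eq:taylor}
F^*=\sum_{j=0}^{d-1}\ \sum_{\sigma,\tau\geq0}\lambda_{j\sigma\tau}(F)\,(\eta/\Lambda)^j(\xi-\xi_0)^\sigma(t-t_0)^\tau.
\end{equation}
The coefficients $\lambda_{j\sigma\tau}(F)$ are rational numbers, depending linearly on $F$.

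\begin{lemma}\label{lem:size}
Let $K\geq1$ and $0\leq k\leq K$. Then
\[
\sum_{j,\sigma,\tau}|\lambda_{j\sigma\tau}(F_{\mu,k})|\leq(K\Lambda^{d+1})^K.
\]
\end{lemma}

\begin{proof}
We claim that $\|a_l\|,\|b_l\|\leq l!\,(2\Lambda^d)^l$. This holds for $l=0$. Multiplication by $\zeta$ increases norms by a factor of at most $\Lambda^d$, so, by induction,
\[
\|e_l\|\leq\sum_{i=1}^l\binom li(l-i)!\,(2\Lambda^d)^{l-i}\Lambda^{di}
=l!\,(2\Lambda^d)^l\sum_{i=1}^l\frac{1}{2^i\,i!}\leq l!\,(2\Lambda^d)^l.
\]
This proves the claim.

Write $F_{\mu,k}^*$ in terms of the monomials $(\eta/\Lambda)^j\xi^\sigma t^\tau$. By \eqref{eq:shift}, the sum of the absolute values of the coefficients is
\[
\sum_{l=0}^k\binom kl\|b_l\|\leq\sum_{l=0}^k(2K\Lambda^d)^l\leq(4K\Lambda^d)^K.
\]
Since $\zeta\in x^{-d}\cR^+$, we have $b_l\in x^{-dl}\cR^+$. Hence $x^{-d}b_l$ has degree at most $d+dl$ in~$\xi$, and every monomial which occurs has $\sigma+\tau\leq d+dk\leq2dK$. As $|\xi_0|,|t_0|\leq1$, expanding around $(\xi_0,t_0)$ multiplies the sum by at most $4^{dK}$. Finally, $4^{d+1}\leq\Lambda$.
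\end{proof}

\begin{lemma}\label{lem:coprime}
Suppose that $\zeta$ is not split. Let $F$ be a non-trivial $\bZ$-linear combination of the $F_{1,k}$, and let $G$ be a non-trivial $\bZ$-linear combination of the $F_{x^d,k}$. Then $F$ and $G$ are coprime in $L[z]$.
\end{lemma}

\begin{proof}
Suppose that they have a common factor
\[
E(z)=z^e-\theta z^{e-1}+\cdots\in L[z],\qquad e\geq1.
\]
The leading coefficient of $F$ is a non-zero integer, and its other coefficients are regular at the finite places. By Gauss's lemma, $\theta$ is regular at the finite places.

Similarly, the leading coefficient of $G^*\in\cR_0[t]$ is a non-zero integer, and its other coefficients are regular at the infinite places. It has the monic factor
\[
E(\zeta+t)=t^e+(e\zeta-\theta)t^{e-1}+\cdots.
\]
So $e\zeta-\theta$ is regular at the infinite places. Therefore $\zeta=\theta/e+(e\zeta-\theta)/e$ is split, a contradiction.
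\end{proof}

\subsection{Proof of Proposition~\ref{prop:box}}

\subsubsection{Parameters}

Put $A=B^{2d}$. Let $R$ be the least integer with $U^R\geq A^2$, and let $T$ be the greatest integer with $\rho^{10dT}\leq U$. By \eqref{eq:params}, we have $R,T\geq1$ and
\[
R\leq\frac{5d\log B}{\log U},\qquad
\frac{\log U}{20d\log\rho}\leq T\leq\frac{\log U}{10d\log\rho}.
\]
The last condition in \eqref{eq:params} then gives $T\log V\geq4d\log B$. Thus
\begin{equation}\label{eq:tails}
U^{-R}\leq A^{-2}\quad\text{and}\quad V^{-T}\leq A^{-2}.
\end{equation}

Put
\[
n=dRT,\qquad K=2n,\qquad M=(K\Lambda^{d+1})^K.
\]
Then $K\leq d\log B/\log\rho\leq d\log B$. Since $8d<\Lambda$, it follows that $8K\Lambda^{d+1}<\rho$, and so
\begin{equation}\label{eq:cost}
8^KM<\rho^K\leq B^d.
\end{equation}

\subsubsection{Constructing the polynomials}

Fix $\mu\in\{1,x^d\}$. Let $\Phi$ be the $n\times(K+1)$ matrix with entries
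\[
\frac{\lambda_{j\sigma\tau}(F_{\mu,k})}{(K+1)M},
\]
whose rows are indexed by the triples with $j<d$, $\sigma<R$ and $\tau<T$, and whose columns are indexed by $0\leq k\leq K$. By Lemma~\ref{lem:size}, the absolute values of the entries have sum at most one. So the operator norm of $\Phi$ is at most one. Let $\vm=(m_0,\dots,m_K)$ be the vector given by Lemma~\ref{lem:LLL}, and put
\[
F_\mu=\sum_{k=0}^Km_kF_{\mu,k}.
\]

Let $p\in\Sigma$, and evaluate the expansion \eqref{eq:taylor} of $F_\mu^*$ at $(p,t(p))$. By \eqref{eq:eta}, we have $|\eta(p)/\Lambda|\leq1$. Each of the $n$ terms with $\sigma<R$ and $\tau<T$ has absolute value at most
\[
(K+1)M\,|\Phi\vm|_2\leq(K+1)2^KMA^{-1}.
\]
By Lemma~\ref{lem:size} and \eqref{eq:tails}, the remaining terms together contribute at most
\[
(K+1)M\,|\vm|_2\,A^{-2}\leq(K+1)2^KMA^{-1}.
\]
Using \eqref{eq:cost}, we obtain
\[
|F_\mu^*(p,t(p))|\leq(n+1)(K+1)2^KMA^{-1}\leq8^KMB^{-2d}<B^{-d}.
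\]
By Lemma~\ref{lem:integral}, $F_\mu(p,z(p))=0$.

Let $F$ and $G$ be the polynomials obtained in this way for $\mu=1$ and $\mu=x^d$, respectively. Both vanish at $(p,z(p))$ for every $p\in\Sigma$.

\subsubsection{Eliminating the extra coordinate}

If $F$ or $G$ has degree zero in $z$, then it is a non-zero multiple of $1$ or of $x^d$, and so $\Sigma$ is empty. Otherwise, put
\[
Q=\Res_z(F,G)\in\cR^+.
\]
This lies in the ideal of $\cR^+[z]$ generated by $F$ and $G$, so it vanishes on $\Sigma$. Resultants are unchanged by translation of the variable. Hence
\[
Q=\Res_t\bigl(F(\zeta+t),G(\zeta+t)\bigr)
\]
is a determinant of order at most $2K$ with entries in $\cR_d$. It follows that $Q\in\cR^+\cap\cR_{2dK}$. In other words, $Q$ is represented by a polynomial in $x$ and $y$ of total degree at most $2dK$.

If $\zeta$ is not split, then $Q\neq0$ in $\cR$, by Lemma~\ref{lem:coprime}. Since $g$ is irreducible, B\'ezout's theorem gives
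\[
\#\Sigma\leq2d^2K\leq2d^3\log B.
\]

\subsubsection{The algorithm}

We have $K\leq d\log B$. For $l\leq K$, the elements $a_l$ and $b_l$ involve only powers $x^i$ with $|i|\leq2dK$, and their norms were bounded in the proof of Lemma~\ref{lem:size}. So these elements and the matrices $\Phi$ can be computed in polynomial time. By Lemma~\ref{lem:LLL}, the same is true of $F$, $G$ and $Q$.

If $F$ or $G$ has degree zero, or if $Q=0$ in $\cR$, return the empty list. Otherwise, $\Res_y(Q,g)$ is a non-zero element of $\bZ[x]$, and it vanishes at $x(p)$ for every $p\in\Sigma$. Find its rational roots $x_0$, and return the points $(x_0,y_0)$ for which $y_0$ is a rational root of $g(x_0,y)$.
\qed

\section{Proving Theorems \ref{thm:int} and \ref{thm:rat}}\label{sec:thms}

Let $g$ and $\Lambda$ be obtained from $f$ as in Section~\ref{sec:normal}, and put
\[
B_0=(d+1)N,\qquad\rho=\Lambda^{d+2}\lceil\log_2(2B_0)\rceil.
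\]
By \eqref{eq:Lambda}, we have $\log\rho=O(\log\Delta)$. For every $B\leq2B_0$, the first condition of \eqref{eq:params} holds, and $2d^3\log B\leq\rho$.

For the counting statements, we fix a test monomial which is not split, using Lemma~\ref{lem:nonsplit}. The algorithms need not identify one. They run through all the test monomials, take the union of the resulting lists, undo the change of coordinates \eqref{eq:change}, and discard the points which are not required.

\subsection{Proof of Theorem~\ref{thm:int}}

By \eqref{eq:change}, it suffices to treat the integer points of $g=0$ with $|x|\leq B_0$.

There are at most $3d\rho^{10d}$ such points with $|x|\leq\rho^{10d}$. We find them by solving for $y$ at each value of $x$.

Every other point satisfies $U\leq|x|\leq2U$ for one of the integers $U=2^i\rho^{10d}\leq B_0$, with $i\geq0$. There are at most $\rho$ such values of $U$. For each of them, put
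\[
B=2U,\qquad V=\rho^{160d^2},\qquad\xi_0=0.
\]
Since $\log B\leq2\log U$, the conditions \eqref{eq:params} hold. An integer point $p$ in this range has $|\xi(p)|\leq U^{-1}$. It therefore belongs to the set $\Sigma$ of Section~\ref{sec:boxes} for one of the values
\[
t_0\in\{0,\,1/V,\,\dots,\,(V-1)/V\}.
\]
By Proposition~\ref{prop:box}, the total number of points is at most
\[
3d\rho^{10d}+\rho\cdot V\cdot\rho\leq\rho^{161d^2}=\Delta^{O(d^2)}.
\]
The algorithm calls Proposition~\ref{prop:box} at most $d^2\rho V$ times, and each call costs $\rho^{O(1)}$ bit operations.
\qed

\subsection{Proof of Theorem~\ref{thm:rat}}

The change of coordinates \eqref{eq:change} extends to $\bP^2$. At most $2d$ points of the projective curve lie on the line at infinity or on the line $x=0$, and we find the rational ones directly. At any other point of height at most $N$, we have $x=r/s$ in lowest terms, with $0<|r|,s\leq B_0$.

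It suffices to treat the points with $s\leq|r|$. The others are dealt with by applying the same argument to the $\Lambda$-normalised equation \eqref{eq:infinity}.

Put $B=B_0$ and $U=V=2^e$, where
\[
e=9d\,\Bigl\lceil\sqrt{\lceil\log_2B\rceil\,\lceil\log_2\rho\rceil}\,\Bigr\rceil.
\]
Then
\begin{equation}\label{eq:U}
(\log U)^2\geq80d^2\log B\log\rho
\quad\text{and}\quad
\log U=O\bigl(d\sqrt{\log N\log\Delta}\bigr).
\end{equation}
For the second estimate we may assume that $N>d$, so that $\log B=O(\log N)$; if $N\leq d$, the theorem follows by testing all points of $\bP^2(\bQ)$ of height at most $N$. Each of $d$, $\log B$ and $\log\rho$ is at most $U$. We shall bound the number of points, and the running time, by $U^{O(1)}$.

If $U>B$, we solve for $y$ at each of the at most $2B^2$ values of $x$.

If $U\leq B$, then \eqref{eq:U} gives $U\geq\rho^{80d^2}$, so the conditions \eqref{eq:params} hold. The points in question are covered by the sets $\Sigma$ with
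\[
\xi_0\in U^{-1}\bZ\cap[-1,1],\qquad t_0\in U^{-1}\bZ\cap[0,1).
\]
There are at most $3U^2$ of these sets. By Proposition~\ref{prop:box}, each has at most $\rho\leq U$ elements, which are found in $U^{O(1)}$ bit operations.
\qed

\section{Proving Corollaries \ref{cor:smale} and \ref{cor:uniform}}\label{sec:cors}

\subsection{Proof of Corollary~\ref{cor:smale}}

We have $d^2\leq2\size(f)$ and $\log H\leq\size(f)$. Hence, if $\log N$ is exponentially bounded, then
\[
d^2\log\Delta=d^4\log d+d^3\log H+d^2\log\log N
\]
is bounded by a fixed power of $\size(f)$. Given a bound of Baker type, we take such an $N$ and run the algorithm of Theorem~\ref{thm:int}. It stops in exponentially bounded time. This proves (2) and the ``if'' part of (1). Conversely, an algorithm cannot write down more digits than it takes steps.
\qed

\subsection{Proof of Corollary~\ref{cor:uniform}}

We may assume that the coefficients of $f$ are coprime, and that $N$ is large in terms of $d$. Following \cite{EV05}, we distinguish two cases according to the size of $H$. Put $\kappa=1/(2c_2^2)$.

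Suppose first that $\log H\leq\kappa d^{-5}\log N$. Since $N$ is large,
\[
\log\Delta=d^2\log d+d\log H+\log\log N\leq2\kappa d^{-4}\log N.
\]
Theorem~\ref{thm:rat} then gives $n(f,N)\leq N^{1/d}$.

Now suppose that $\log H>\kappa d^{-5}\log N$. We use the following estimate of Walsh \cite{Wal15} (see also \cite[\S3]{CCDN20}): if $f$ is absolutely irreducible of degree $d$, with coprime integer coefficients of maximal absolute value $H$, then
\[
n(f,N)\ll_d N^{2/d}\,\frac{\log(2H)}{H^{1/d^2}}+\log N.
\]
Since $\log(2H)\ll_dH^{1/(2d^2)}$, this gives $n(f,N)\ll_dN^{2/d-\kappa/(2d^7)}$.

In both cases, the corollary holds with $c_3=\kappa/2$.
\qed

\end{document}
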